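# Nonlinear caustics in dispersive equations: the first cusp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weakly nonlinear high-frequency waves at the moment their rays first focus. For equations of Schrödinger type with arbitrary dispersion relation, in any dimension, we follow the solution up to and into a nondegenerate cusp caustic. The nonlinearity may have either sign and any size. We prove that the rescaled wave converges to a universal nonlinear analogue of the Pearcey function, as predicted by Haberman and Sun in 1985. We also determine the peak amplitude and the sharp error of geometric optics up to the caustic time. The proof adapts a matched expansion that Anderson, Chaturvedi, and Graham developed for viscous shock formation, and it does not rely on integrability of the equation.

## 1. Introduction

We consider dispersive equations on $\mathbb R^d$ with rapidly oscillating data:
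$$
i\varepsilon\partial_t\psi=\omega(\varepsilon D)\psi+V(x)\psi+g(\varepsilon|\psi|^2)\psi,\qquad \psi(0,x)=A(x)e^{i\phi(x)/\varepsilon}. \tag{1.1}
$$
Here $D=-i\nabla$, and the wavelength $\varepsilon$ is small. The basic example is the Gross–Pitaevskii equation
$$
i\varepsilon\partial_t\psi=-\tfrac{\varepsilon^2}{2}\Delta\psi+V\psi+\kappa\varepsilon|\psi|^2\psi .
$$
The class also contains hyperbolic and semirelativistic Schrödinger equations. Taking $\omega=\sum_j(1-\cos\xi_j)$ and restricting to $\varepsilon\mathbb Z^d$ gives the discrete nonlinear Schrödinger equation.

The scaling in (1.1) is that of weakly nonlinear geometric optics. The wave travels along the rays of the linear problem, while the nonlinearity changes its phase at leading order. When the rays focus, both the predicted amplitude and the nonlinear phase diverge. This raises several questions:

> *Does the solution survive until the first caustic? How large does it become, and how accurate is geometric optics at that time? What replaces the diffraction pattern of the linear theory?*

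Haberman and Sun [HS] argued formally that a special solution of the one-dimensional cubic Schrödinger equation describes the first cusp. We prove this for (1.1).

**Theorem 1.1** (informal). *If the first caustic is nondegenerate and forms at time $t_*$, then $\psi$ exists until $t_*+M\varepsilon^{1/2}$ for any fixed $M$ and all small $\varepsilon$. On this interval it can be approximated to every order in $\varepsilon$ by solving transport equations and one-dimensional Schrödinger equations.*

**Corollary 1.2** (informal). *Near the caustic, $\psi$ has size $\varepsilon^{-1/4}$ and resembles a universal profile depending on one real parameter. For $d\le7$, the $L^2$ error of geometric optics on $[0,t_*]$ is of exact order $\varepsilon^{d/8}$.*

Precise versions appear in Theorem 1.3 and Corollaries 1.4 and 1.5. To our knowledge, these are the first rigorous results on a nonlinear layer at a generic caustic for a conservative, non-integrable equation.

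### 1.1. Setup

We assume the following of the equation and the data.

**(H1)** The functions $\omega,V,g$ are real and smooth, and $g(0)=0$. The potential $V$ is bounded with all derivatives. For some $m_0\ge0$, we have $|\partial^\alpha\omega(\xi)|\le C_\alpha\langle\xi\rangle^{m_0}$ for every $\alpha$.

**(H2)** $A\in C_c^\infty(\mathbb R^d;\mathbb C)$. The phase $\phi$ is real, and $\nabla\phi$ is bounded with all derivatives.

The rays $(X,P)(t,a)$ solve
$$
\dot X=\nabla\omega(P),\qquad \dot P=-\nabla V(X),\qquad (X,P)(0,a)=(a,\nabla\phi(a)).
$$
Let $J=\det D_aX$. The action $S(t,a)$ is determined by $S(0,a)=\phi(a)$ and
$$
dS=P\cdot dX-(\omega(P)+V(X))\,dt.
$$
Our geometric hypothesis is that the first caustic is nondegenerate.

**(H3)** On $[0,t_*]\times\mathbb R^d$, $J$ vanishes at exactly one point $(t_*,a_*)$. At this point $\partial_tJ<0$, $\nabla_a^2J$ is positive definite, and $A(a_*)\ne0$.

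This is the birth of a cusp, the generic first singularity of a family of rays [AGV]. If $\omega=|\xi|^2/2$ and $V=0$, it holds when the least eigenvalue of $\nabla^2\phi$ has a unique negative nondegenerate minimum and is simple there. An example is $\phi=\exp(-\sum_j c_jx_j^2)$ with $c_1>c_j>0$ for $j\ge2$.

Write $(x_*,p_*)=(X,P)(t_*,a_*)$. Since $\partial_tJ\ne0$, the range of $D_aX(t_*,a_*)$ is a hyperplane. Let $\mathbf n$ be its normal. We show in Lemma 2.1 that $\beta:=\mathbf n\cdot\nabla^2\omega(p_*)\mathbf n$ is nonzero. Replacing $\psi$ by $\bar\psi$ reverses the sign of $\beta$ and of $g$, so there is no loss in assuming:

**(H4)** $\beta>0$.

We set
$$
\kappa:=g'(0),\qquad \mu:=\frac{\kappa|A(a_*)|^2}{|\partial_tJ(t_*,a_*)|}.
$$
Before the caustic, geometric optics predicts $\psi\approx\psi^{\rm WKB}:=b_0e^{iS/\varepsilon}$. Along each ray,
$$
b_0=J^{-1/2}A(a)e^{i\Theta},\qquad \Theta=-\kappa|A(a)|^2\int_0^t\frac{dt'}{J(t',a)}. \tag{1.2}
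$$

### 1.2. Matched expansions

Our strategy comes from the study of viscous shock formation by Anderson, Chaturvedi, and Graham [ACG], which builds on [CG]. We take three ideas from it.

1. Only one direction becomes singular, so the inner problem is scalar and one-dimensional.
2. The outer and inner expansions can be matched through terms that are homogeneous for the scaling of an inverse cubic.
3. The growth rate of perturbations has a time integral that is only logarithmic in the small parameter. A sufficiently accurate approximate solution is therefore close to a true one.

The same inverse cubic governs a cusp caustic. Lemma 2.1 provides a smooth phase $\theta$ and smooth coordinates $(\tau,u,y)\in\mathbb R\times\mathbb R\times\mathbb R^{d-1}$ centered at $(t_*,x_*)$. Here $\tau$ is a positive multiple of $t-t_*$. Our inner coordinates are
$$
T=\varepsilon^{-1/2}\tau,\qquad U=\varepsilon^{-3/4}u,\qquad Y=\varepsilon^{-1/4}y. \tag{1.3}
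$$
In these coordinates $Y$ is a parameter at leading order, and the inner equation is
$$
i\partial_T\Psi+\tfrac12\partial_U^2\Psi=\mu|\Psi|^2\Psi. \tag{1.4}
$$
Where the cubic $s^3-Ts+U$ has a single real root $\hat s$, put
$$
\hat S=U\hat s-\tfrac12T\hat s^2+\tfrac14\hat s^4,\qquad \hat J=3\hat s^2-T.
$$
In Proposition 4.1 we construct a distinguished global solution $\Psi_\mu$ of (1.4). It behaves like $\hat J^{-1/2+i\mu}e^{i\hat S}$ in the distant past and at spatial infinity, and it also solves the ordinary differential equation
$$
\partial_U^3\Psi-6\mu|\Psi|^2\partial_U\Psi+T\partial_U\Psi-iU\Psi=0. \tag{1.5}
$$
For $\mu=0$ it is the Pearcey integral $(2\pi i)^{-1/2}\int e^{i(Us-Ts^2/2+s^4/4)}\,ds$.

### 1.3. Main results

**Theorem 1.3.** *Assume (H1)–(H4), and fix $M>0$ and $n,p\in\mathbb N$. For all sufficiently small $\varepsilon$, (1.1) has a unique solution in $C([0,t_*+M\varepsilon^{1/2}];H^\infty)$. For suitable parameters, the approximate solution $\psi^{\rm app}$ of Proposition 6.2 satisfies*
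$$
\sup_{0\le t\le t_*+M\varepsilon^{1/2}}\|\psi-\psi^{\rm app}\|_{H^n}\le C\varepsilon^p.
$$

Existence is part of the claim. Focusing equations with $d\ge2$ are allowed, and their solutions can blow up.

**Corollary 1.4.** *Assume (H1)–(H4). There is a constant $c_*\ne0$ such that for every $\eta>0$,*
$$
\psi=c_*\,\varepsilon^{-1/4}\exp\Big(\frac{i\theta}{\varepsilon}+\frac{i\mu}{2}\log\varepsilon\Big)\Big[\Psi_\mu(T-|Y|^2,U)+O(\varepsilon^{1/4-\eta})\Big]
$$
*uniformly for $(T,U,Y)$ in compact sets.*

Positive values of $T$ are included, so the corollary covers the birth of the region in which three rays overlap. The nonlinearity affects the intensity as well as the phase. Indeed,
$$
|\Psi_\mu(T,0)|^2=|T|^{-1}\big(1-3\mu T^{-2}+O(T^{-4})\big)\quad\text{as }T\to-\infty, \tag{1.6}
$$
so distinct values of $\mu$ give distinct diffraction patterns.

**Corollary 1.5.** *Assume (H1)–(H4). Then*
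$$
\lim_{\varepsilon\to0}\varepsilon^{1/4}\|\psi(t_*)\|_{L^\infty}=|c_*|\max_{U,Y}|\Psi_\mu(-|Y|^2,U)|.
$$
*If $d\le7$, there is $C\ge1$ such that for small $\varepsilon$,*
$$
C^{-1}\varepsilon^{d/8}\le\sup_{0\le t\le t_*}\|\psi-\psi^{\rm WKB}\|_{L^2}\le C\varepsilon^{d/8}.
$$

Our results have two limits. We do not treat times $t-t_*\gg\varepsilon^{1/2}$, which involve fully developed folds and the connection formulas of [HS]. We also use the gauge invariance of (1.1), so real wave equations that generate harmonics are not covered.

### 1.4. Related work

**1.4.1. Linear and formal theory.** The linear cusp goes back to Pearcey [P], and its uniform asymptotics are classical [L, D]. For weakly nonlinear waves, Haberman [H] found the second Painlevé equation at a fold, and Haberman and Sun [HS] found (1.4) at a cusp. Hunter and Keller [HK] classified the amplitudes at which a caustic becomes nonlinear. Kitaev [K] and Suleimanov and Habibullin [SH] studied the associated special functions by isomonodromic methods. The profile and its description by an ordinary differential equation originate in this literature. Our contribution is the proof that solutions of (1.1) converge to it.

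**1.4.2. Rigorous nonlinear geometric optics.** The approximation (1.2) is well understood on time intervals that end strictly before the caustic [C3]. Joly, Métivier, and Rauch treated caustics of semilinear hyperbolic equations whose nonlinearity is globally Lipschitz [JMR1] or dissipative [JMR2]. For conservative Schrödinger equations, the closest results are those of Carles [C1, C2], who described the nonlinear crossing of a focal point. There the initial phase is quadratic and all rays meet at once, which is not generic. Carles and Gosse [CGo] examined the cusp heuristically and numerically.

**1.4.3. Universality at a first singularity.** Universal profiles at a gradient catastrophe have been obtained through integrability for the KdV equation [ClG] and the Benjamin–Ono equation [BMM]. Matched expansions yield them for viscous shock formation [CG, ACG]; see [WYZ] for the continuation past formation in the Burgers equation. Our setting differs from these viscous problems in several ways. It is multidimensional, the inner equation has no comparison principle, and the outer phase diverges logarithmically.

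### 1.5. Organization

Section 2 outlines the argument and describes the ray geometry. We construct the outer expansion in Section 3 and the inner profile in Section 4, and we match them in Section 5. Section 6 corrects the matched approximation to arbitrary order. We prove the main results in Section 7.

## 2. Proof overview

### 2.1. Notation

We translate so that $(t_*,x_*)=(0,0)$. The data are then posed at $t_0=-t_*$, which also becomes the lower limit of integration in (1.2). Set
$$
\delta=\varepsilon^{1/4},\qquad L=\delta^{-\gamma},
$$
where $\gamma\in(0,1/2]$ will be small. We fix $M$ and work on $t_0\le t\le M\delta^2$, with $\varepsilon$ sufficiently small.

The outer expansion will be truncated at an order $K$. Implicit constants may depend on $\gamma$ and $K$, but not on $\varepsilon$. **The exponent in an expression $L^C$ never depends on $\gamma$ or $K$.** Every power of $|\log\delta|$ is $o(L)$.

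We use the norms $\|f\|_{H^n_\varepsilon}^2=\sum_{|\alpha|\le n}\|(\varepsilon\partial)^\alpha f\|_{L^2}^2$ and the residual
$$
\mathcal E(\psi)=i\partial_t\psi-\varepsilon^{-1}\big[\omega(\varepsilon D)+V+g(\varepsilon|\psi|^2)\big]\psi.
$$
Our solutions will satisfy $\varepsilon|\psi|^2\lesssim\delta^2$, so we may assume that $g$ has compact support. We write $g(r)=r\tilde g(r)$. Finally, $\chi$ is a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

### 2.2. Cusp coordinates

We give $t$ weight $2$ and $u$ weight $3$. We give weight $1$ to $y$, $s$, and $a-a_*$. The symbol $O_j$ denotes a smooth function whose Taylor series at the base point contains only monomials of weight at least $j$. Linear changes of $x$ and positive rescalings of $t$ preserve our hypotheses and the value of $\mu$.

**Lemma 2.1.** *After such changes, we can write $x=(x_1,y)$ with $\partial_1^2\omega(p_*)=1$. There are smooth functions $\theta(t,x)$, $u=x_1-h(t,y)$, and*
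$$
G(t,y,s)=s^2\big[\tfrac12(|y|^2-t)+\tfrac14s^2+O_3\big]
$$
*with $h(0)=0$, $\nabla_yh(0)=0$, and $\nabla_x\theta(0)=p_*$, such that the following hold.*

*(i) Near $(0,a_*)$, the ray parameters $(t,a)$ can be smoothly exchanged for $(t,y,s)$ near $0$, where $y$ is the transverse position of the ray. With $j_*=-\partial_tJ(0,a_*)$,*
$$
u=-G_s,\qquad S=\theta+us+G,\qquad J=j_*(3s^2+|y|^2-t)+O_3.
$$

*(ii) For independent variables $(t,x,s)$,*
$$
\theta_t+su_t+\omega(\nabla\theta+s\nabla u)+V=\tfrac12s^2+O_3.
$$

*Proof.* Choose coordinates with $\mathbf n=e_1$, and let $\mathbf r$ span the kernel of $D_aX$ at the base point. The matrix $(D_aX)^\top D_aP$ is symmetric, and $(D_aX,D_aP)$ is injective. Hence $D_aP\,\mathbf r$ is a nonzero multiple of $e_1$. It follows that $(\zeta,y):=(P_1,X_2,\dots,X_d)$ can replace $a$ as local coordinates.

The function $F(t,\zeta,y)=S-X_1\zeta$ satisfies
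$$
X_1=-F_\zeta,\qquad F_t+\omega(\zeta,\nabla_yF)+V(-F_\zeta,y)=0. \tag{2.1}
$$
At the base point, $F_\zeta$ and its gradient in $(\zeta,y)$ vanish. Also $J=-F_{\zeta\zeta}\det D_a(\zeta,y)$. So by (H3), $F_{\zeta\zeta}$ is, up to $O_3$, a nonzero multiple of $Q-t$. Here $Q$ is a positive definite quadratic form in $(\zeta-p_{*,1},y)$.

Differentiating (2.1) twice in $\zeta$ at the base point gives $F_{t\zeta\zeta}=-\beta$. Thus $\beta\ne0$, and the multiple is $\beta$. We complete the square in $Q$ and rescale $x_1$, $t$, and $y$. This gives $\beta=1$ and
$$
F_{\zeta\zeta}=3s^2+|y|^2-t+O_3,\qquad s=\zeta-\zeta_0(y),
$$
with $\zeta_0$ affine.

Now define $\theta,u,G$ by expanding about $s=0$:
$$
\varphi:=x_1\zeta+F=\theta+us+G,\qquad G=G_s=0\ \text{ at }s=0.
$$
On the rays, $\varphi_\zeta=0$ and $\varphi=S$. This proves (i).

By (2.1), $\varphi_t+\omega(\nabla_x\varphi)+V(x)$ is a smooth multiple of $x_1+F_\zeta=u+G_s=O_3$. At fixed $\zeta$ we have
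$$
\varphi_t=\theta_t+su_t-\tfrac12s^2+O_3,\qquad \nabla_x\varphi=\nabla\theta+s\nabla u+O_3.
$$
This proves (ii). ∎

After this normalization, $\tau=t$ in (1.3). We cut off $\theta$ and $h$ away from the origin. Then $(t,u,y)$ are global coordinates, and $dx=du\,dy$. Following [ACG], we measure proximity to the singularity with a homogeneous distance:
$$
\mathfrak d=(t^6+u^4+|y|^{12})^{1/12},\qquad \mathfrak D=\mathfrak d/\delta=(T^6+U^4+|Y|^{12})^{1/12}.
$$
Fix a closed ball $B$ containing $\operatorname{supp}A$ in its interior, and let
$$
\mathcal A=\{(t,a):a\in B,\ t_0\le t\le c_0|a-a_*|^2\}\setminus\{(0,a_*)\}.
$$

**Lemma 2.2.** *If $c_0$ is small, the map $(t,a)\mapsto(t,X)$ is injective on $\mathcal A$, and there*
$$
J\asymp\mathfrak d^2\asymp|t|+|a-a_*|^2.
$$
*Near the origin, points of $\mathcal A$ satisfy $t\le\frac1{10}(s^2+|y|^2)$. If $a\in B$, $t_0\le t\le M\delta^2$, and $(t,a)\notin\mathcal A$, then $\mathfrak d\lesssim\delta$.*

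*Proof.* For $t<0$, $X(t,\cdot)$ is a local diffeomorphism and $X-a$ is bounded, so it is a global diffeomorphism. If $X(0,a)=X(0,b)$ with $a\ne b$, one of the two labels is regular. The implicit function theorem then produces a collision at negative times. Thus $X(0,\cdot)$ is injective.

By compactness, a collision at a small positive time can only involve labels near $a_*$. There the bound $t\le\frac1{10}(s^2+|y|^2)$ follows from the smallness of $c_0$. For two such labels with the same $(t,y)$,
$$
\frac{G_s(s_1)-G_s(s_2)}{s_1-s_2}=s_1^2+s_1s_2+s_2^2+|y|^2-t+O_3>0. \tag{2.2}
$$
This proves injectivity. The remaining claims follow near the origin from Lemma 2.1(i), which gives $|u|=|s|\,|s^2+|y|^2-t+O_3|$. Elsewhere they follow by compactness. ∎

We identify $\mathcal A$ with its image in spacetime. Each $X(t,\cdot)$ is onto, since $X-a$ is bounded. So near the origin, the image contains every point with $t\le M\delta^2$ and $\mathfrak d\ge\delta L/2$.

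### 2.3. Matching and closure

We use the outer expansion where $\mathfrak D\gtrsim L$. There each term gains a factor $\mathfrak D^{-4}$ over its predecessor. Where $\mathfrak D\lesssim L$, we use $\Psi_\mu$. Gluing the two leaves a residual of relative size $\delta L^C$, supported in the inner region.

Here we depart from [ACG]. In place of a doubly indexed grid of matching terms, we remove this residual by iterating the linearization of (1.4) on the window $-36L^2\le T\le M$. Each step gains a factor $\delta$ and loses a power of $L$, which is harmless when $\gamma$ is small.

The resulting approximate solution obeys $|\psi^{\rm app}|^2\lesssim(|t|+\delta^2)^{-1}$. Grönwall's inequality therefore costs only a fixed power of $\varepsilon$.

## 3. The outer expansion

### 3.1. Symbols

Let $\mathcal S^m$ be the class of smooth functions on $\mathcal A$ such that, for all $i$ and $\alpha$,
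$$
|\partial_t^i\partial_a^\alpha f|\le C_{i,\alpha}\,\mathfrak d^{m-2i-|\alpha|}(2+|\log\mathfrak d|)^{C_{i,\alpha}}.
$$
Orders add under products, and any $O_j$ lies in $\mathcal S^j$. We have $J^{-1}\in\mathcal S^{-2}$ and $\nabla_xS-p_*\in\mathcal S^1$. The operator $\nabla_x=(D_aX)^{-\top}\nabla_a$ lowers the order by $3$.

Near the origin, the same class is obtained from derivatives in $(t,y,s)$ with weights $(2,1,1)$, or in $(t,u,y)$ with weights $(2,3,1)$. The first statement holds because the change of variables is smooth and preserves $t$. The second follows from the chain rule, $u=-G_s$, and
$$
G_{ss}^{\pm1}\in\mathcal S^{\pm2},\qquad \nabla_yG_s\in\mathcal S^2,\qquad G_{st}\in\mathcal S^1.
$$

Finally, since $\mathfrak d^2\asymp|t|+|a-a_*|^2$, integration along rays from $t_0$ maps $\mathcal S^m$ to $\mathcal S^{m+2}$ whenever $m\le-2$. In particular, $e^{i\Theta}\in\mathcal S^0$ and $b_0\in\mathcal S^{-1}$.

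The transport operator is
$$
\mathcal Tb=\partial_tb+\nabla\omega(\nabla S)\cdot\nabla b+\tfrac12\operatorname{div}[\nabla\omega(\nabla S)]\,b=J^{-1/2}\,\partial_t|_a(J^{1/2}b).
$$
By (1.2), $i\mathcal Tb_0=\kappa|b_0|^2b_0$. The linearization of this equation has a coefficient that is not integrable in time. Nevertheless, it causes no loss of order.

**Lemma 3.1.** *Let $m\le-1$ and $f\in\mathcal S^{m-2}$. The solution of*
$$
i\mathcal Tb-\kappa(2|b_0|^2b+b_0^2\bar b)=f,\qquad b|_{t=t_0}=0,
$$
*lies in $\mathcal S^m$.*

*Proof.* Write $b=J^{-1/2}e^{i\Theta}\tilde b$ and $\tilde f=-iJ^{1/2}e^{-i\Theta}f\in\mathcal S^{m-1}$. Along each ray,
$$
\partial_t\tilde b=\tilde f-2i\kappa J^{-1}A\operatorname{Re}(\bar A\tilde b),\qquad\text{and so}\qquad \partial_t\operatorname{Re}(\bar A\tilde b)=\operatorname{Re}(\bar A\tilde f).
$$
Integrating the second equation and then the first gives $\tilde b\in\mathcal S^{m+1}$. ∎

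### 3.2. A standard expansion

Choose an integer $m_1$ with $2m_1>m_0+d$. Then
$$
\omega(\varepsilon D)f(x)=\int k(z)(1-\Delta_z)^{m_1}[f(x-\varepsilon z)]\,dz, \tag{3.1}
$$
where $k$ is bounded and rapidly decreasing. Restricting the integral to $|z|\le\varepsilon^{-1/8}$ changes the operator by $O(\varepsilon^\infty)$ as a map from $H_\varepsilon^{n+2m_1}$ to $H_\varepsilon^n$. Up to this error, $\omega(\varepsilon D)$ has range $\varepsilon^{7/8}$, which is much less than $\delta^3$. We call this property *quasi-locality*.

For $f=be^{iS/\varepsilon}$, write $f(x-\varepsilon z)=e^{iS(x)/\varepsilon}e^{-iz\cdot\nabla S(x)}\Gamma(\varepsilon,z)$, where
$$
\Gamma(\eta,z)=b(x-\eta z)\exp\Big(i\eta\int_0^1(1-\sigma)\,z\cdot\nabla^2S(x-\sigma\eta z)z\,d\sigma\Big).
$$
Taylor expansion in $\eta$ turns (3.1) into
$$
e^{-iS/\varepsilon}\omega(\varepsilon D)(be^{iS/\varepsilon})\sim\sum_{j\ge0}\varepsilon^j\mathcal D_jb. \tag{3.2}
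$$
Here $\mathcal D_0=\omega(\nabla S)$, and $i\partial_t-\mathcal D_1=i\mathcal T$ when $\partial_t$ is taken at fixed $x$.

Each $\mathcal D_jb$ is a sum of terms
$$
c(\nabla S)\,\partial^{\alpha_0}b\prod_{l=1}^r\partial^{\alpha_l}\nabla S,
$$
where $c$ is smooth, $|\alpha_l|\ge1$ for $l\ge1$, and $\sum_{l\ge0}|\alpha_l|=j$. Such a term has order $m-3j+r$ when $b\in\mathcal S^m$. The part of $\mathcal D_2$ with $r=0$ is $-\frac12\nabla^2\omega(\nabla S):\nabla^2$. Moreover, $\partial_{x_1}=\partial_u$, while $\partial_{x_l}$ lowers the order by only $2$ for $l\ge2$, because $\nabla_yh(0)=0$. Therefore
$$
\mathcal D_j:\mathcal S^m\to\mathcal S^{m-3j},\qquad \mathcal D_2+\tfrac12\partial_u^2:\mathcal S^m\to\mathcal S^{m-5}. \tag{3.3}
$$

Where $\mathfrak D\ge L$, each $\eta$-derivative of $\Gamma$ costs at most $\delta^{-3}$ and a power of $\langle z\rangle$. Derivatives $\partial_z$ and $\varepsilon\partial_x$ cost only powers of $\langle z\rangle$. So for $b\in\mathcal S^m$, the remainder in (3.2) after $j$ terms is $O(\delta^{j-|m|-1})$ in this region, and so are its $\varepsilon\partial_x$-derivatives.

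Substituting $e^{iS/\varepsilon}\sum_k\varepsilon^kb_k$ in (1.1) gives, for $k\ge1$,
$$
i\mathcal Tb_k-\kappa(2|b_0|^2b_k+b_0^2\bar b_k)=\mathcal D_2b_{k-1}+\kappa\sum_{\substack{k_1+k_2+k_3=k\\k_l<k}}b_{k_1}\bar b_{k_2}b_{k_3}+f_k. \tag{3.4}
$$
The force $f_k$ collects two kinds of terms:

- the terms $\mathcal D_jb_{k+1-j}$ with $j\ge3$;
- products of $2j+1$ factors $b_{k_l}$ or $\bar b_{k_l}$, with $j\ge2$ and $\sum k_l=k+1-j$, which come from the Taylor series of $g$.

We take $b_k|_{t=t_0}=0$ for $k\ge1$. Each $b_k$ is supported on rays issuing from $\operatorname{supp}A$.

### 3.3. Outer estimates

Define
$$
\psi^{\rm out}=e^{iS/\varepsilon}\sum_{k=0}^K\varepsilon^kb_k,\qquad \chi_r=\chi\Big(\frac{\mathfrak D}{rL}\Big).
$$
By Lemma 2.2, $\psi^{\rm out}$ extends by zero to a smooth function on $\{\mathfrak D\ge L/2\}$.

**Proposition 3.2.** *For all $k$, we have $b_k\in\mathcal S^{-1-4k}$ and $f_k\in\mathcal S^{-2-4k}$. Suppose $\tilde\psi=\psi^{\rm out}$ where $\mathfrak D\ge2L$, and each $H^n_\varepsilon$ norm of $\tilde\psi$ is bounded by a power of $\varepsilon^{-1}$. Then*
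$$
\|(1-\chi_3)\mathcal E(\tilde\psi)\|_{H_\varepsilon^n}\lesssim\delta^{-3}L^{-4K}.
$$

*Proof.* We argue by induction on $k$. The two kinds of terms in $f_k$ have orders $-5-4k+j$ with $j\ge3$, and $-5-4k+2j$ with $j\ge2$. The other terms on the right of (3.4) have order $-3-4k$. Lemma 3.1 then gives $b_k\in\mathcal S^{-1-4k}$.

By quasi-locality, we may compute $(1-\chi_3)\mathcal E(\tilde\psi)$ from $\psi^{\rm out}$. Expand $\omega$ and $g$ until the remainders are below the claimed bound. For $g$ this is possible because $\varepsilon|\psi^{\rm out}|^2\lesssim\delta^2$. What remains is $e^{iS/\varepsilon}$ times a finite sum of terms in $\varepsilon^k\mathcal S^{-3-4k}$ with $k>K$. These are supported in a bounded set. Together with their $\varepsilon\partial_x$-derivatives, they are bounded by $\delta^{-3}L^{-4K-4}$ times a power of $|\log\delta|$. ∎

## 4. The inner profile

### 4.1. Homogeneous expansion

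In this subsection there is no variable $Y$. On
$$
\mathcal O=\{T\le|U|^{2/3}\}\setminus\{0\},
$$
the root $\hat s$ is unique and $\hat J\asymp\mathfrak D^2$. The rays of (1.4) are the level sets of $\hat s$. In the coordinates $(T,\hat s)$, the region $\mathcal O$ has the form $\{T\le c\hat s^2\}$, so backward rays remain in it. We call $f$ homogeneous of degree $z$ if $f(r^2T,r^3U)=r^zf(T,U)$ for $r>0$.

Put
$$
\hat{\mathcal T}=\partial_T+\hat s\partial_U-\tfrac12\hat J^{-1},\qquad \hat b_0=\hat J^{-1/2+i\mu}.
$$
Then $i\hat{\mathcal T}\hat b_0=\mu|\hat b_0|^2\hat b_0$. The series $e^{i\hat S}\sum_k\hat b_k$ formally solves (1.4) if, for $k\ge1$,
$$
i\hat{\mathcal T}\hat b_k-\mu\big(2|\hat b_0|^2\hat b_k+\hat b_0^2\overline{\hat b_k}\big)=-\tfrac12\partial_U^2\hat b_{k-1}+\mu\sum_{\substack{k_1+k_2+k_3=k\\k_l<k}}\hat b_{k_1}\overline{\hat b_{k_2}}\hat b_{k_3}. \tag{4.1}
$$
If $f$ denotes the right side, then $\tilde b=\hat b_k/\hat b_0$ must satisfy
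$$
\partial_T|_{\hat s}\,\tilde b=-if/\hat b_0-2i\mu\hat J^{-1}\operatorname{Re}\tilde b. \tag{4.2}
$$
We integrate the real part and then the imaginary part from $T=-\infty$. By induction, the integrands are homogeneous of degree $-2-4k$, so the integrals converge. This defines $\hat b_k$ as a smooth function on $\mathcal O$, homogeneous of degree $-1-4k+2i\mu$. Let $\Psi^K=e^{i\hat S}\sum_{k\le K}\hat b_k$.

**Proposition 4.1.** *For each $\mu\in\mathbb R$, (1.4) has a unique smooth solution $\Psi_\mu$ on $\mathbb R^2$ with the following property. For all $M,K,i,j$,*
$$
|\partial_T^i\partial_U^j(\Psi_\mu-\Psi^K)|\lesssim\mathfrak D^{2i+j-4K-5}\quad\text{where }T\le M\text{ and }\mathfrak D\text{ is large}. \tag{4.3}
$$
*This solution satisfies (1.5) and (1.6).*

We write $\Psi$ for $\Psi_\mu$. In the presence of $Y$, the functions $\Psi$ and $\Psi^K$ are evaluated at $(T-|Y|^2,U)$. For $T\le M$ we have $1+|T-|Y|^2|^{1/2}+|U|^{1/3}\asymp1+\mathfrak D$. So (4.3) will imply
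$$
|\partial_T^i\partial_U^j\partial_Y^\alpha\Psi|\lesssim(1+\mathfrak D)^{2i+j+3|\alpha|-1}. \tag{4.4}
$$

### 4.2. Weighted estimates

We now allow any $d\ge1$. For $T\le M$, set
$$
\lambda=\langle T\rangle^{1/2},\qquad \mathsf m=(1+\lambda^{-6}U^2+\lambda^{-6}|Y|^6)^{1/2},
$$
$$
\|w\|_{k,T}^2=\sum_{l+j+|\alpha|\le k}\big\|\mathsf m^l(\lambda^{-1}\partial_U)^j(\lambda^{-3}\partial_Y)^\alpha w\big\|_{L^2}^2.
$$

**Lemma 4.2.** *Let $T'\le T\le M$.*

*(i) If $Q$ obeys (4.4) with $i=0$, then $\|Qw\|_{k,T}\le C_k\lambda^{-1}\|w\|_{k,T}$.*

*(ii) We have $\|e^{i(T-T')\partial_U^2/2}w\|_{k,T}\lesssim(\langle T'\rangle/\langle T\rangle)^{C_k}\|w\|_{k,T'}$.*

*(iii) Given (4.4), define*
$$
\mathcal Lw=i\partial_Tw+\tfrac12\partial_U^2w-\mu(2|\Psi|^2w+\Psi^2\bar w).
$$
*The Cauchy problem for $\mathcal Lw=f$ is well posed in these norms, and*
$$
\|w(T)\|_{k,T}\lesssim\langle T'\rangle^{C_k}\Big(\|w(T')\|_{k,T'}+\int_{T'}^T\|f(\sigma)\|_{k,\sigma}\,d\sigma\Big).
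$$

*Proof.* Since $1+\mathfrak D\asymp\lambda\mathsf m^{1/3}$, we have
$$
|(\lambda^{-1}\partial_U)^j(\lambda^{-3}\partial_Y)^\alpha Q|\lesssim\lambda^{-1}\mathsf m^{j+|\alpha|}.
$$
The product rule gives (i).

For a solution $z$ of the free equation, the flux term in $\frac d{dT}\int\mathsf m^{2l}|z|^2$ is bounded by
$$
C\lambda^{-2}\|\mathsf m^lz\|_{L^2}\|\mathsf m^{l-1}\lambda^{-1}\partial_Uz\|_{L^2}.
$$
The logarithmic time derivatives of $\lambda$ and $\mathsf m$ are also $O(\lambda^{-2})$. Thus the norm grows at rate at most $C_k\langle T\rangle^{-1}$, which proves (ii).

By (i), the potential terms in $\mathcal L$ are bounded operators of norm $O(\langle T\rangle^{-1})$. Duhamel's formula gives well-posedness, and Grönwall's inequality gives the estimate in (iii). ∎

### 4.3. Construction of the profile

*Proof of Proposition 4.1.* Fix $M$ and take $d=1$. Choose $R_0$ large and $R_k\to\infty$ rapidly, and form the Borel sum
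$$
\Psi^\flat=e^{i\hat S}\sum_{k\ge0}\big(1-\chi(\mathfrak D/R_k)\big)\hat b_k.
$$
On $\{T\le M\}$ this function is smooth and satisfies (4.3) and (4.4). Its residual $f^\flat$ in (1.4) is Schwartz on this half-plane. Property (4.3) for all $K$ says exactly that $W=\Psi-\Psi^\flat$ is Schwartz there. The equation for $W$ is
$$
i\partial_TW+\tfrac12\partial_U^2W=\mu\big(|\Psi^\flat+W|^2(\Psi^\flat+W)-|\Psi^\flat|^2\Psi^\flat\big)-f^\flat. \tag{4.5}
$$

*Step 1: The distant past.* As in modified scattering [O], we solve (4.5) by Duhamel's formula from $T=-\infty$. Fix $k\ge1$ and consider the ball
$$
\sup_{T\le T_1}|T|^N\|W\|_{k,T}\le1.
$$
By Lemma 4.2(i)–(ii), the terms linear in $W$ contribute an operator of norm at most $C_k'/(N-C_k)$. This is below $1/4$ for large $N$.

Sobolev embedding gives $\|W_1W_2\|_{k,T}\lesssim\lambda^{1/2}\|W_1\|_{k,T}\|W_2\|_{k,T}$. So the nonlinear terms and $f^\flat$ contribute arbitrarily little when $T_1$ is very negative. The Duhamel map is therefore a contraction.

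The fixed points for different $k$ and $N$ agree at early times, by uniqueness in the larger ball. We obtain a solution all of whose norms decay faster than any power as $T\to-\infty$. The same argument shows that it is the only such solution.

On bounded time intervals, $\|W\|_{k,T}\asymp\|W\|_{H^k}+\|\langle U\rangle^kW\|_{L^2}$. The usual product estimates yield
$$
\tfrac d{dT}\|W\|_{k,T}\lesssim(1+\|W\|_{L^\infty}^2)\|W\|_{k,T}+1.
$$
Thus $W$ remains Schwartz as long as $\int\|W\|_{L^\infty}^2\,dT$ is finite.

*Step 2: Global existence.* Suppose $W$ ceases to exist at a time $T_+\le M$. We split the solution into a part of finite mass and a small tail, in the spirit of [VV]. For large $R$, set
$$
\Psi_R=(1-\chi(|U|/R))\Psi^\flat,\qquad Z=\Psi-\Psi_R,\qquad H=R^{1/3}.
$$
On $[T_+-1,T_+]$ we have $|\Psi_R|\le CH^{-1}$, and the residual of $\Psi_R$ is bounded in $L^2$. Given $T_2\in[T_+-1,T_+)$, we can take $R$ so large that $\|Z(T_2)\|_{L^2}^2\le C_0H$. All constants in this step are independent of $T_2$ and $R$.

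Consider an interval of length $\ell\le c H^{-2}$, contained in $[T_2,T_+)$, at whose start $\|Z\|_{L^2}^2\le2C_0H$. Let $\mathsf S$ be the norm of $Z$ in $L_T^\infty L^2_U\cap L_T^4L_U^\infty$ on this interval. The Strichartz inequality [Caz, Theorem 2.3.3] gives
$$
\mathsf S\le C\big(H^{1/2}+\ell^{1/2}\mathsf S^3+\ell H^{-2}\mathsf S+\ell\big).
$$
If $c$ is small, a continuity argument yields $\mathsf S\le CH^{1/2}$.

The term $\mu|Z|^2Z$ does not change the mass of $Z$. So on an interval of length $\ell=cH^{-2}$ or less, $\|Z\|_{L^2}^2$ increases by at most
$$
C\big(H^{-1}\ell^{3/4}\mathsf S^3+\ell H^{-2}\mathsf S^2+\ell\mathsf S\big)\le C'H^{-1}.
$$
Hence the bound $\|Z\|_{L^2}^2\le2C_0H$ survives for at least $c'H^2$ consecutive intervals. Together they have a length $c''>0$ independent of $T_2$ and $R$.

Taking $T_2>T_+-c''$, we find that $Z\in L^4_TL^\infty_U$ up to $T_+$. This contradicts Step 1. So $W$ exists on $\{T\le M\}$, and (4.5) controls its time derivatives. By uniqueness, $\Psi$ does not depend on $M$.

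*Step 3: The identities.* Let $\mathcal Z$ denote the left side of (1.5). For any smooth solution of (1.4), the expression $iU\Psi-T\partial_U\Psi$ lies in the kernel of $\mathcal L$ by Galilean invariance. So does $\partial_U^3\Psi-6\mu|\Psi|^2\partial_U\Psi$, since the complex modified KdV flow commutes with (1.4) [FT]. Thus $\mathcal L\mathcal Z=0$.

By (4.3), $\mathcal Z\sim e^{i\hat S}\sum_k z_k$, with $z_k$ homogeneous of degree $2-4k+2i\mu$. The first term is $z_0=-i(\hat s^3-T\hat s+U)\hat b_0=0$. If $z_k$ were the first nonzero term, then $z_k/\hat b_0$ would solve (4.2) with $f=0$. Its degree $3-4k$ is negative, so it tends to zero along backward rays. By (4.2) its real part vanishes, and then so does its imaginary part.

It follows that $\mathcal Z$ is Schwartz on $\{T\le M\}$. Sending $T'\to-\infty$ in Lemma 4.2(iii) gives $\mathcal Z=0$.

Finally, on the ray $\hat s=0$ we have $\partial_U^2\hat b_0/\hat b_0=(-3+6i\mu)|T|^{-3}$. Then (4.2) gives $\operatorname{Re}(\hat b_1/\hat b_0)=-\frac32\mu T^{-2}$, and (1.6) follows. ∎

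## 5. Outer–inner matching

We now regard $\hat s,\hat J,\hat S,\hat b_k$ as functions of $(t,u,y)$, evaluated at $(t-|y|^2,u)$.

Near the origin, this point lies in $\mathcal O$ whenever $(t,u,y)\in\mathcal A$. Indeed, if $t>|y|^2$, then Lemma 2.2 gives $t\le s^2/9$ and $|u|\ge|s|^3/2$. Separating the cases $|y|^2\le2t$ and $|y|^2>2t$, we also find
$$
|t-|y|^2|^{1/2}+|u|^{1/3}\asymp\mathfrak d.
$$
So by homogeneity, $\hat s\in\mathcal S^1$, $\hat J^{\pm1}\in\mathcal S^{\pm2}$, and $\hat b_k\in\mathcal S^{-1-4k}$.

**Proposition 5.1.** *There is a constant $c_*\ne0$ with $\kappa|c_*|^2=\mu$ such that, near the origin,*
$$
S-\theta-\hat S\in\mathcal S^5,\qquad b_k-c_*\hat b_k\in\mathcal S^{-4k}\quad\text{for all }k\ge0.
$$

*Proof.* The equations defining $s$ and $\hat s$ give
$$
(s-\hat s)(s^2+s\hat s+\hat s^2+|y|^2-t)=O_4.
$$
The second factor lies in $\mathcal S^2$ and is $\gtrsim\mathfrak d^2$. Hence $s-\hat s\in\mathcal S^2$. Since $\hat s$ is a critical point of the model quartic, Lemma 2.1(i) yields
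$$
S-\theta-\hat S\in\mathcal S^5,\qquad J-j_*\hat J\in\mathcal S^3.
$$

For $a$ near $a_*$ and all times under consideration, factor $J=(t_c(a)-t)j(t,a)$. Here $t_c$ and $j$ are smooth, and $j>0$. Then $1/J$ differs from $[j(t_c(a),a)(t_c(a)-t)]^{-1}$ by a smooth function. Integrating in (1.2),
$$
\Theta=\mu(a)\log(t_c(a)-t)+\vartheta(t,a),
$$
with $\mu(a)$ and $\vartheta$ smooth and $\mu(a_*)=\mu$. Moreover, $(t_c-t)/\hat J-1\in\mathcal S^1$. This proves the claim for $k=0$, with
$$
c_*=j_*^{-1/2}A(a_*)e^{i\vartheta(0,a_*)}.
$$

Next we compare the transport operators. Along rays, $\dot y$ and $\dot s$ are smooth, and
$$
\dot u=-G_{st}-G_{ss}\dot s-\nabla_yG_s\cdot\dot y=s+O_2.
$$
Also $\partial_t|_a\log J+\hat J^{-1}\in\mathcal S^{-1}$. Therefore $\mathcal T-\hat{\mathcal T}$ maps $\mathcal S^m$ to $\mathcal S^{m-1}$.

Now let $k\ge1$, and assume the claim for smaller indices. Multiply $c_*\hat b_k$ by a fixed cutoff near the origin and subtract it from $b_k$. Since $\kappa|c_*|^2=\mu$, equations (3.4) and (4.1) show that the difference solves the problem in Lemma 3.1 with a force made up of:

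- $f_k$, and terms supported away from the origin;
- terms in which $\mathcal T-\hat{\mathcal T}$ or $\mathcal D_2+\frac12\partial_u^2$ appears;
- terms in which a difference $b_l-c_*\hat b_l$ with $l<k$ appears.

Each lies in $\mathcal S^{-2-4k}$, by Proposition 3.2, (3.3), and induction. Lemma 3.1 completes the proof. ∎

To pass from inner to outer variables, define
$$
(\mathcal Iw)(t,x)=c_*\delta^{-1+2i\mu}e^{i\theta/\varepsilon}w(T,U,Y).
$$
Then $\|\mathcal Iw\|_{L^2}=|c_*|\delta^{d/2}\|w\|_{L^2}$. Our first approximation is
$$
\psi^{[0]}=(1-\chi_1)\psi^{\rm out}+\chi_1\mathcal I\Psi,\qquad \Phi=\mathcal I^{-1}\psi^{[0]}.
$$

**Corollary 5.2.** *If $4K\gamma\ge1$, then for every multi-index $\alpha$,*
$$
|\partial_{T,U,Y}^\alpha(\Phi-\Psi)|\lesssim\delta L(1+\mathfrak D)^{C_\alpha},
$$
*where $C_\alpha$ is independent of $\gamma$ and $K$.*

*Proof.* The difference is $(1-\chi_1)(\mathcal I^{-1}\psi^{\rm out}-\Psi)$. By homogeneity,
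$$
\mathcal I\Psi^K=c_*e^{i(\theta+\hat S)/\varepsilon}\sum_{k\le K}\varepsilon^k\hat b_k,
$$
with the right side evaluated in the outer variables.

First suppose $L\le\mathfrak D\le c/\delta$ for a small fixed $c$. Up to logarithms, Proposition 5.1 bounds the difference of the phases by $\delta\mathfrak D^5$. In inner units, it bounds the difference of the $k$th amplitudes by $\delta\mathfrak D^{-4k}$. Each derivative costs a fixed power of $\mathfrak D$, and the logarithms are $o(L)$. By (4.3), $\Psi-\Psi^K$ contributes at most $\mathfrak D^{3|\alpha|-4K}\le\delta\mathfrak D^{3|\alpha|}$.

If instead $\mathfrak D\ge c/\delta$, then $\partial^\alpha\Phi$ and $\partial^\alpha\Psi$ are each $O(\mathfrak D^{3|\alpha|})$, and $1\lesssim\delta\mathfrak D$. ∎

## 6. Inner corrections

### 6.1. Inner equations

We call a $\delta$-dependent differential operator in $(U,Y)$ *tame* if each derivative of its coefficients is bounded by a polynomial in $(T,U,Y)$, uniformly in $\delta$. Fix $N\ge2$, and let $\omega_N$ be the Taylor polynomial of $\omega$ at $p_*$ of degree $N$.

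**Lemma 6.1.** *There is a tame operator $\mathcal R$ such that*
$$
\big[i\partial_t-\varepsilon^{-1}(\omega_N(\varepsilon D)+V)\big]\mathcal Iw=\delta^{-2}\,\mathcal I\big[i\partial_T+\tfrac12\partial_U^2+\delta\mathcal R\big]w.
$$
*For each $n$, there are $k$ and $C$ such that*
$$
\|(\omega-\omega_N)(\varepsilon D)\mathcal Iw\|_{H_\varepsilon^n}\lesssim\delta^{N+1}\langle T\rangle^C\|w\|_{k,T}.
$$

*Proof.* By the chain rule,
$$
\mathcal I^{-1}(i\varepsilon\partial_t)\mathcal I=\delta^2i\partial_T-\theta_t-\delta u_tD_U,
$$
$$
\mathcal I^{-1}(\varepsilon D)\mathcal I=\nabla\theta+\delta\nabla u\,D_U+\delta^3(0,D_Y).
$$
The coefficients are smooth functions of $(t,u,y)=(\delta^2T,\delta^3U,\delta Y)$ with bounded derivatives. Their commutators with $\delta D_U$ are $\delta^4$ times tame. So, modulo $\delta^3$ times a tame operator, the conjugate of $i\varepsilon\partial_t-\omega_N(\varepsilon D)-V$ is $\delta^2i\partial_T-q(\delta D_U)$. Here
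$$
q(s)=\theta_t+su_t+\omega_N(\nabla\theta+s\nabla u)+V,
$$
with the coefficients of this polynomial placed on the left.

By Lemma 2.1(ii), $q(s)=\frac12s^2+O_3$. A coefficient of class $O_j$ becomes $\delta^j$ times tame in the inner variables. Thus $q(\delta D_U)=\frac12\delta^2D_U^2$ modulo $\delta^3$ times a tame operator. Dividing by $\varepsilon=\delta^4$ gives the identity.

For the estimate, note that $|(\omega-\omega_N)(\xi)|\lesssim|\xi-p_*|^{N+1}\langle\xi\rangle^{m_0}$. Each component of $\mathcal I^{-1}(\varepsilon D-p_*)\mathcal I$ is $\delta$ times tame, so the bound follows from Plancherel's theorem. ∎

The nonlinearity transforms in a similar way:
$$
\varepsilon^{-1}g(\varepsilon|\mathcal Iw|^2)\mathcal Iw=\delta^{-2}\mathcal I\mathcal N_\delta(w),\qquad \mathcal N_\delta(w)=|c_*|^2\,\tilde g(\delta^2|c_*w|^2)|w|^2w.
$$
In particular, $\mathcal N_0(w)=\mu|w|^2w$. Each derivative of $\mathcal N_\delta-\mathcal N_0$ is bounded by $\delta^2$ times a polynomial in $|w|$.

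### 6.2. Removing the residual

We write $w=O_*(\delta^r)$ if $w$ vanishes for $T\le-36L^2$ and, for each $k$,
$$
\sup_{T\le M}\|w(T)\|_{k,T}\lesssim\delta^rL^{C_k}.
$$
By our convention, $C_k$ is independent of $\gamma$ and $K$. On this time interval $\lambda\lesssim L$, so up to powers of $L$ these norms are equivalent to the family of Schwartz seminorms. Orders add under products. Tame operators preserve $O_*(\delta^r)$. By Lemma 4.2(iii), so does the solution operator of $\mathcal L$ with zero data at $T=-36L^2$.

**Proposition 6.2.** *Fix $n$ and $N\ge2$. Let $\gamma$ be sufficiently small, and let $4K\gamma\ge N$. There is $w=O_*(\delta)$ such that $\psi^{\rm app}=\psi^{[0]}+\mathcal Iw$ has the initial data in (1.1) and satisfies*
$$
\|\mathcal E(\psi^{\rm app})\|_{H_\varepsilon^n}\lesssim\delta^{N-4}. \tag{6.1}
$$
*Moreover, for small $\varepsilon$,*
$$
\max_{|\alpha|\le n}\|(\varepsilon\partial)^\alpha\psi^{\rm app}\|_{L^\infty}\le C_n(|t|+\delta^2)^{-1/2}, \tag{6.2}
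$$
*with $C_n$ independent of $N$, $\gamma$, and $K$.*

*Proof.* Proposition 3.2 bounds $(1-\chi_3)\mathcal E(\psi^{[0]})$ by $\delta^{N-3}$. To compute $\chi_3\mathcal E(\psi^{[0]})$, quasi-locality allows us to replace $\psi^{[0]}$ by $\chi_8\psi^{[0]}=\mathcal I(\chi_8\Phi)$. Lemma 6.1 then gives
$$
\mathcal E(\psi^{[0]})=\delta^{-2}\mathcal If+O_{H^n_\varepsilon}(\delta^{N-3}L^C),
$$
where
$$
f=\chi_3\big[(i\partial_T+\tfrac12\partial_U^2+\delta\mathcal R)\Phi-\mathcal N_\delta(\Phi)\big].
$$
The profile $\Psi$ solves (1.4), and $\mathfrak D\le6L$ on the support of $f$. So (4.4) and Corollary 5.2 show that $f=O_*(\delta)$.

For any $w=O_*(\delta)$, Lemma 6.1 yields
$$
\mathcal E(\psi^{[0]}+\mathcal Iw)=\delta^{-2}\mathcal I\big[f+\mathcal Lw+\mathcal Q(w)\big]+O_{H_\varepsilon^n}(\delta^{N-3}L^C), \tag{6.3}
$$
where
$$
\mathcal Q(w)=\delta\mathcal Rw-\mathcal N_\delta(\Phi+w)+\mathcal N_\delta(\Phi)+\mathcal N_0'(\Psi)w.
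$$
Here the prime denotes the real differential.

Suppose $w,\tilde w=O_*(\delta)$ and $w-\tilde w=O_*(\delta^r)$. Then
$$
\mathcal Q(w)-\mathcal Q(\tilde w)=\Big[\delta\mathcal R-\int_0^1\big(\mathcal N_\delta'(\Phi+\sigma w+(1-\sigma)\tilde w)-\mathcal N_0'(\Psi)\big)\,d\sigma\Big](w-\tilde w).
$$
By Corollary 5.2, each derivative of the integrand is bounded by $\delta L^C$ times a polynomial in $(U,Y)$. Hence $\mathcal Q(w)-\mathcal Q(\tilde w)=O_*(\delta^{r+1})$.

Set $w_0=0$, and solve $\mathcal Lw_{j+1}=-f-\mathcal Q(w_j)$ with zero data at $T=-36L^2$. By induction, $w_j-w_{j-1}=O_*(\delta^j)$. For $w=w_N$, the bracket in (6.3) equals
$$
\mathcal Q(w_N)-\mathcal Q(w_{N-1})=O_*(\delta^{N+1}).
$$
Only finitely many factors $L^C$ enter the resulting bound, and their exponents do not depend on $\gamma$. Each is at most $\delta^{-1/2}$ once $\gamma$ is small. This proves (6.1). The initial data are correct because $\chi_1$ and $w$ vanish at $t_0$.

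It remains to prove (6.2). The leading terms $(1-\chi_1)b_0$ and $\chi_1\mathcal I\Psi$ are bounded by $C(\mathfrak d+\delta)^{-1}$, with $C$ independent of the parameters. The terms $\varepsilon^kb_k$ with $k\ge1$ are $o(\mathfrak d^{-1})$ on the support of $1-\chi_1$. We have $\mathcal Iw=O(L^C)$, while $(|t|+\delta^2)^{-1/2}\gtrsim(\delta L)^{-1}$ on its support. So $\mathcal Iw$ is also negligible for small $\gamma$.

Finally, a derivative $\varepsilon\partial$ produces a bounded factor when it hits $e^{iS/\varepsilon}$ or $e^{i\theta/\varepsilon}$. It produces a factor $o(1)$ when it hits an amplitude, a cutoff, or $\Psi$. ∎

## 7. Nonlinear closure

*Proof of Theorem 1.3.* We may assume $n>d/2$. The equation is locally well posed in $H^n$. Its solution continues, with all higher regularity, as long as it remains bounded. Let $v=\psi-\psi^{\rm app}$, so that $v(t_0)=0$. We make the bootstrap assumption
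$$
\|v\|_{H_\varepsilon^n}\le\varepsilon^{d/2}. \tag{7.1}
$$

Put $\Lambda=(|t|+\delta^2)^{-1/2}$ and $\mathsf N(z)=\varepsilon^{-1}g(\varepsilon|z|^2)z$. Since $\varepsilon\Lambda^2\le1$, the maps $z\mapsto\Lambda^{-3}\mathsf N(\Lambda z)$ are uniformly smooth on bounded sets. Rescale $x$ by $\varepsilon$ and apply the Moser estimate for composition to $\psi^{\rm app}/\Lambda$ and $v/\Lambda$. By (6.2) and (7.1),
$$
\|\mathsf N(\psi^{\rm app}+v)-\mathsf N(\psi^{\rm app})\|_{H_\varepsilon^n}\le C\Lambda^2\|v\|_{H_\varepsilon^n}.
$$

The operator $\omega(\varepsilon D)+V$ is symmetric. The commutators $[(\varepsilon\partial)^\alpha,\varepsilon^{-1}V]$ with $|\alpha|\le n$ are uniformly bounded from $H^n_\varepsilon$ to $L^2$. Therefore
$$
\frac d{dt}\|v\|_{H_\varepsilon^n}\le\frac{C_1}{|t|+\delta^2}\|v\|_{H_\varepsilon^n}+\|\mathcal E(\psi^{\rm app})\|_{H_\varepsilon^n},
$$
where $C_1$ is independent of $N$, $\gamma$, and $K$.

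The integral of $(|t|+\delta^2)^{-1}$ over $[t_0,M\delta^2]$ is $2\log\delta^{-1}+O(1)$. Grönwall's inequality and (6.1) give
$$
\|v\|_{H_\varepsilon^n}\lesssim\delta^{N-4-2C_1}.
$$
Choose $N$ so that the right side is at most $\varepsilon^{p+n+d}$. Then choose $\gamma$, and finally $K$. For small $\varepsilon$ we have improved on (7.1), so the solution and the estimate extend to $t=M\delta^2$. The theorem follows from $\|v\|_{H^n}\le\varepsilon^{-n}\|v\|_{H^n_\varepsilon}$. ∎

In the remaining proofs we take $n$ and $p$ large, so that $\psi-\psi^{\rm app}$ is negligible in $L^2\cap L^\infty$. We are free to decrease $\gamma$.

*Proof of Corollary 1.4.* On a compact set in the inner variables, $\chi_1=1$ for small $\varepsilon$. There $\mathcal I^{-1}\psi^{\rm app}=\Psi+w$, and $|w|\lesssim\delta L^C\le\varepsilon^{1/4-\eta}$ if $\gamma$ is small. Since $\delta^{2i\mu}=\exp(\frac{i\mu}2\log\varepsilon)$, this is the claim. ∎

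*Proof of Corollary 1.5.* Where $\mathfrak D\ge L$, we have $\delta|\psi|\lesssim L^{-1}+\delta L^C$. Where $\mathfrak D\le L$, we have $\delta|\psi|=|c_*\Psi|+O(\delta L^C)$. Since $\Psi$ tends to zero at infinity, the first statement follows.

For the second, let $t\le0$ and decompose
$$
\psi^{\rm app}-\psi^{\rm WKB}=\chi_1\mathcal I(\Psi-\Psi^0)+\chi_1(\mathcal I\Psi^0-\psi^{\rm WKB})+(1-\chi_1)(\psi^{\rm out}-\psi^{\rm WKB})+\mathcal Iw.
$$
The variables $(u,y)$ have total weight $d+2$. We show that the last three terms are $o(\delta^{d/2})$ in $L^2$.

- By Proposition 5.1, the second term is bounded pointwise by $L^4$ times a power of $|\log\mathfrak d|$. It is supported in $\{\mathfrak d\le2\delta L\}$, so its norm is $O(\delta^{d/2+1}L^C)$.
- For $d\le7$, Proposition 3.2 bounds the norm of the third term by $\delta^{d/2}L^{d/2-4}$ times a power of $|\log\delta|$.
- The norm of the fourth term is $O(\delta^{d/2+1}L^C)$.

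It remains to consider the first term. By (4.3), $|\Psi-\Psi^0|\lesssim\min(\mathfrak D^{-1},\mathfrak D^{-5})$ for $T\le0$. For $d\le7$ this is bounded in $L^2(dU\,dY)$, uniformly in $T$, which gives the upper bound.

At $t=0$, dominated convergence yields
$$
\delta^{-d/2}\|\psi-\psi^{\rm WKB}\|_{L^2}\to|c_*|\,\|(\Psi-\Psi^0)|_{T=0}\|_{L^2}.
$$
The limit is positive, because $\Psi$ is bounded near the origin and $\Psi^0$ is not. Since $\delta^{d/2}=\varepsilon^{d/8}$, the proof is complete. ∎

## References

[ACG] J. Anderson, S. Chaturvedi, and C. Graham, *Shock formation in 1D conservation laws II: Vanishing viscosity*, arXiv:2506.17156.

[AGV] V. I. Arnold, S. M. Gusein-Zade, and A. N. Varchenko, *Singularities of Differentiable Maps*, Vol. I, Birkhäuser, 1985.

[BMM] E. Blackstone, P. D. Miller, and M. D. Mitchell, *Universality in the small-dispersion limit of the Benjamin–Ono equation*, arXiv:2410.21581.

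[C1] R. Carles, *Geometric optics with caustic crossing for some nonlinear Schrödinger equations*, Indiana Univ. Math. J. 49 (2000).

[C2] R. Carles, *Geometric optics and long range scattering for one-dimensional nonlinear Schrödinger equations*, Comm. Math. Phys. 220 (2001).

[C3] R. Carles, *WKB analysis for nonlinear Schrödinger equations with potential*, Comm. Math. Phys. 269 (2007).

[CGo] R. Carles and L. Gosse, *Numerical aspects of nonlinear Schrödinger equations in the presence of caustics*, Math. Models Methods Appl. Sci. 17 (2007).

[Caz] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS, 2003.

[CG] S. Chaturvedi and C. Graham, *The inviscid limit of viscous Burgers at nondegenerate shock formation*, Ann. PDE 9 (2023).

[ClG] T. Claeys and T. Grava, *Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann–Hilbert approach*, Comm. Math. Phys. 286 (2009).

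[D] J. J. Duistermaat, *Oscillatory integrals, Lagrange immersions and unfolding of singularities*, Comm. Pure Appl. Math. 27 (1974).

[FT] L. D. Faddeev and L. A. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, 1987.

[H] R. Haberman, *Nonlinear transition layers—the second Painlevé transcendent*, Stud. Appl. Math. 57 (1977).

[HS] R. Haberman and R. Sun, *Nonlinear cusped caustics for dispersive waves*, Stud. Appl. Math. 72 (1985).

[HK] J. K. Hunter and J. B. Keller, *Caustics of nonlinear waves*, Wave Motion 9 (1987).

[JMR1] J.-L. Joly, G. Métivier, and J. Rauch, *Nonlinear oscillations beyond caustics*, Comm. Pure Appl. Math. 49 (1996).

[JMR2] J.-L. Joly, G. Métivier, and J. Rauch, *Caustics for dissipative semilinear oscillations*, Mem. Amer. Math. Soc. 144 (2000).

[K] A. V. Kitaev, *Caustics in 1+1 integrable systems*, J. Math. Phys. 35 (1994).

[L] D. Ludwig, *Uniform asymptotic expansions at a caustic*, Comm. Pure Appl. Math. 19 (1966).

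[O] T. Ozawa, *Long range scattering for nonlinear Schrödinger equations in one space dimension*, Comm. Math. Phys. 139 (1991).

[P] T. Pearcey, *The structure of an electromagnetic field in the neighbourhood of a cusp of a caustic*, Philos. Mag. 37 (1946).

[SH] B. I. Suleimanov and I. T. Habibullin, *Symmetries of the Kadomtsev–Petviashvili equation, isomonodromic deformations, and nonlinear generalizations of the special functions of wave catastrophes*, Theoret. and Math. Phys. 97 (1993).

[VV] A. Vargas and L. Vega, *Global wellposedness for 1D non-linear Schrödinger equation for data with an infinite $L^2$ norm*, J. Math. Pures Appl. 80 (2001).

[WYZ] C. Wang, Y. Yang, and Z. Zhang, *The inviscid limit of viscous Burgers through shock formation and development*, arXiv:2610.16420.
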